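\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{propn}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\BC}{\mathbb C}
\newcommand{\BF}{\mathbb F}
\newcommand{\CA}{\mathcal A}
\newcommand{\CD}{\mathcal D}
\newcommand{\CH}{\mathcal H}
\newcommand{\CI}{\mathcal I}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CV}{\mathcal V}
\newcommand{\SH}{\mathsf H}
\newcommand{\bH}{\mathbf H}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fm}{\mathfrak m}
\newcommand{\la}{\lambda}
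\newcommand{\pa}{\partial}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Xo}{X^{\circ}}

\begin{document}
\title{Analytic Langlands Correspondence with Tame Ramification for All Simple Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
\begin{center}{\bf Abstract}\end{center}
{\small
We determine the spectrum of the quantised Hitchin system for every simple simply connected complex group and every punctured Riemann surface of negative Euler characteristic. The punctures carry arbitrary spherical unitary principal series representations. The Hecke operators have pure point spectrum with finite multiplicities, and this spectrum is exactly the set of real opers, as conjectured by Etingof, Frenkel and Kazhdan. Square-integrability is obtained by representing solutions of the Hitchin system as periods of iterated Hecke kernels. The existence of an eigenfunction for every real oper is obtained by letting a compact surface degenerate to the double of the punctured one.
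}
\end{quote}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The analytic Langlands correspondence of Etingof, Frenkel and Kazhdan \cite{EFK1,EFK2}, which builds on a proposal of Teschner \cite{Te}, predicts the spectrum of the quantised Hitchin system of a complex simple group $G$ on a Riemann surface with punctures. The square-integrable eigenfunctions should be labelled by real opers, that is, opers for the dual group whose monodromy is real. In genus zero the system is the Gaudin model in principal series representations. Since the Hamiltonians are unbounded, the problem is best posed for the Hecke operators, a family of integral operators commuting with them.

The correspondence was established in rank one on the sphere, for four or five punctures in \cite{EFK1,EFK3}, and for any number of punctures by Ambrosino and Teschner \cite{AT}. Their separation of variables turns each real oper into an eigenfunction. In higher rank, Dimakis and Wentworth \cite{DW} have shown that real $\mathrm{SL}_n$-opers on a compact surface are discrete. Our aim is to prove that the spectrum is the set of real opers for all simple $G$, in every genus, and for any positive number of punctures.

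For general $G$ we have no separation of variables at our disposal, and the geometric Langlands theorem \cite{GR} does not cover punctures. We shall use three substitutes.

The first concerns boundedness. On a compact surface, the Hecke eigensheaf of the uniformising oper is a Hodge module, in line with the picture of Donagi and Pantev \cite{DP}. Its lowest Hodge piece provides a Schur test for the Hecke operators.

The second concerns square-integrability. We apply as many Hecke operators as there are Hamiltonians, and integrate their positions against a determinant built from the tangent directions to the space of opers. The result solves the Hitchin system, and it inherits its growth from the Hecke kernels. No information on the wobbly locus is needed. This construction is related to the averaging functors of \cite{FGV} and the multiplication kernels of \cite{KO}.

The third concerns the existence of single-valued solutions. On a compact surface, the geometric Langlands theorem implies that the monodromy of the Hitchin system is a regular function of the monodromy of the oper, compatible with complex conjugation. We show that enough of this property survives when the surface degenerates to the double of a punctured one. Degenerations of this kind were introduced into the Betti theory by Nadler and Yun \cite{NY}.

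Two further predictions are not proved here: that the eigenspaces are one-dimensional, and that the Hecke operators are compact. We show that the eigenspaces are finite-dimensional, and obtain the spectral decomposition without using compactness.

\section{Analytic Langlands correspondence}

Let $G$ be simple and simply connected, with Borel subgroup $B$, maximal torus $T$ and adjoint dual group $G^\vee$. Let $X$ be a compact Riemann surface of genus $g$, let $S=\{z_1,\dots,z_s\}\subset X$ with $2g-2+s>0$, and put $\Xo=X\setminus S$. The main theorem is about $s\geq1$. The constructions of Sections 2 and 3 will also be used for $s=0$.

\subsection{Quantisation of the Hitchin system}

Let $\Bun$ be the stack of $G$-bundles on $X$ with reductions to $B$ at $S$. We divide all automorphism groups by the centre of $G$. We write $K$ for the canonical bundle and $N$ for the dimension, and assume $N>0$. A \emph{chart} is a smooth map from a variety to $\Bun$. Reductions to the unipotent radical of $B$ form a $T^S$-torsor $\widetilde\Bun\to\Bun$.

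Fix purely imaginary weights $\nu=(\nu_1,\dots,\nu_s)$. The Hilbert space $\CH_\nu$ consists of square-integrable half-densities on $\Bun$, twisted by the unitary character $|t^\nu|^2$ of $T^S$. This amounts to placing a spherical principal series representation at each puncture. We call $\nu$ \emph{generic} if the coordinates of the $\nu_j$ in the basis of fundamental weights are linearly independent over $\mathbb Q$. Let $D_\nu$ be the sheaf of holomorphic differential operators on $K^{1/2}$ twisted by $\nu$.

Let $\Op_\nu$ be the space of $G^\vee$-opers with logarithmic poles at $S$ whose residue at $z_j$ has the same invariants as $\nu_j$. The residues are regular elements. All these opers are connections on the same bundle $P$ over $X$. For a representation $V$ of $G^\vee$, the associated bundle $\CV$ has a filtration with
\begin{equation}\label{gr}
\gr\CV=\bigoplus_k V_k\otimes K_X(S)^k,
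\end{equation}
where $V_k$ is the principal grading. The connection induces the principal nilpotent $f$ on $\gr\CV$. The space $\Op_\nu$ is affine of dimension $N$. In Drinfeld--Sokolov form,
\[
\nabla_\chi=\nabla_0+\sum_{i=1}^N\chi_i\,p_i,\qquad p_i\in H^0(X,K_X\otimes\mathrm{ad}\,P),
\]
with $p_i$ valued in the Kostant slice. We write $\sigma_\chi$ for the local system on $\Xo$, and $V_\chi$ for $(\CV,\nabla_\chi)$. If $V=V_\la$ is irreducible, $s_\la$ denotes its highest weight section.

We use the following facts \cite{BD,EFK1,F1}. The algebra $R_\nu=\CO(\Op_\nu)$ maps to $\Gamma(\Bun,D_\nu)$, and the images $\SH_i$ of the $\chi_i$ quantise Hitchin's Hamiltonians. This holds polynomially in complex $\nu$. On $\widetilde\Bun$ the invariants of the residues act as the corresponding invariant polynomials in the generators of $T^S$. Transposition maps $R_\nu$ onto $R_{-\nu}$.

Let $\fm_\chi\subset R_\nu$ be the ideal of $\chi$, put $\Delta_\chi=D_\nu/D_\nu\fm_\chi$, and let $u$ be its generator. The nilpotent cone is isotropic \cite{BKV}, so a general bundle is very stable. Fix an affine open set $U\subset\Bun$ of very stable bundles without automorphisms, on which $K^{1/2}$ and $\widetilde\Bun$ are trivial. Then $\BF_\chi=\Delta_\chi|_U$ is a flat vector bundle whose rank does not depend on $\chi$ or $\nu$.

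For $\chi\in\Op_\nu$ and $\chi'\in\Op_{-\nu}$, consider the system
\begin{equation}\label{system}
\SH_i\psi=\chi_i\psi,\qquad \overline{\SH'_i}\,\psi=\overline{\chi_i'}\,\psi,\qquad i=1,\dots,N,
\end{equation}
where $\SH_i'\in R_{-\nu}$. Its single-valued solutions on $U$ correspond to flat sesquilinear pairings of $\BF_\chi$ with $\BF_{\chi'}$. Equivalently, they correspond to morphisms $\BF_{\chi'}\to\BF_\chi^\dagger$, where $\dagger$ denotes the conjugate dual.

\subsection{Hecke operators}

For a dominant coweight $\la$ of $G$ put $\la^*=-w_0\la$ and $n=\langle2\rho,\la\rangle$. The stack $\Hk_\la$ classifies modifications $E\dashrightarrow E'$ of type $\la$ at a point $x\in\Xo$. Its projections $q,q'$ to $E$ and $E'$ are smooth. For fixed $x$ their fibres are $n$-dimensional orbits in the affine Grassmannian. There is a canonical nowhere vanishing section $\omega_\la$ of
\[
K_{\Hk_\la/\Xo}\otimes q^*K^{-1/2}\otimes q'^*K^{-1/2}\otimes K_X^{-n/2},
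\]
and exchanging $E$ with $E'$ exchanges $|\omega_\la|$ with $|\omega_{\la^*}|$ \cite{BD,EFK2}. After choosing a coordinate at $x$, the Hecke operator is defined by
\begin{equation}\label{hecke}
\langle H_\la(x)\psi,\psi_1\rangle=\int_{\Hk_\la(x)}|\omega_\la|^2\;q'^*\psi\;\overline{q^*\psi_1}.
\end{equation}
The twist causes no difficulty, since $E$ and $E'$ agree near $S$. Convergence of \eqref{hecke} is part of what has to be proved.

\subsection{Formulation of the analytic Langlands correspondence}

The diagram automorphism $-w_0$ acts on local systems and on opers. We denote it by $*$, so that $\chi^*\in\Op_{-\nu}$, and put $\sigma^\dagger=\bar\sigma^*$. An isomorphism $h:\sigma_{\chi'}\simeq\sigma_\chi^\dagger$ gives flat sesquilinear pairings of $V_{\la,\chi}$ with $V_{\la,\chi'}$. They are normalised in Section \ref{algebra}.

\begin{defn}
An oper $\chi\in\Op_\nu$ is real if $\sigma_\chi\simeq\bar\sigma_\chi$, or equivalently if there is an isomorphism $h_\chi:\sigma_{\chi^*}\simeq\sigma_\chi^\dagger$.
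\end{defn}

Let $\CH_\chi$ be the finite-dimensional space of all single-valued solutions of \eqref{system} on $U$ with $\chi'=\chi^*$.

\begin{thm}\label{main}
Let $s\geq1$, and let $\nu$ be any purely imaginary parameter.
\begin{itemize}
\item[a)] The operators $H_\la(x)$ are bounded on $\CH_\nu$ and commute. The adjoint of $H_\la(x)$ is $H_{\la^*}(x)$.
\item[b)] For every real oper $\chi$ the space $\CH_\chi$ is nonzero and contained in $\CH_\nu$. There is an orthogonal decomposition
\[
\CH_\nu=\widehat{\bigoplus_{\chi\ \mathrm{real}}}\ \CH_\chi .
\]
\item[c)] The operator $H_\la(x)$ acts on $\CH_\chi$ by the scalar $h_\chi(s_\la(x),s_\la(x))$, and these eigenvalues determine $\chi$.
\end{itemize}
\end{thm}

\begin{cor}\label{cor}
The real opers form a discrete subset of $\Op_\nu$. If $\chi,\chi_1\in\Op_\nu$ have complex conjugate monodromies, then $\chi=\chi_1$.
\end{cor}

\begin{rem}
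The proof gives $\dim\CH_\chi=\dim\End\BF_\chi$. Simplicity of the spectrum is therefore equivalent to irreducibility of $\BF_\chi$ for real $\chi$.
\end{rem}

\section{Hecke operators on distributions}

\subsection{Monodromy of opers}

The following lemma adapts an argument of Arinkin reported in \cite{EFK4}.

\begin{lem}\label{opers}
Let $\chi\in\Op_\nu$, and let $V$ be a nontrivial irreducible representation.
\begin{itemize}
\item[a)] The local system $\sigma_\chi$ is irreducible and has no automorphisms. In particular, $V_\chi$ is semisimple.
\item[b)] The classes of $p_1,\dots,p_N$ in $H^1(\Xo,\End V_\chi)$ are linearly independent.
\item[c)] If $s\geq1$ and $\nu$ is generic, the monodromy of $\chi$ is Zariski dense.
\end{itemize}
\end{lem}

\begin{proof}
A flat subbundle of an associated bundle extends to a subbundle over $X$. Its degree is a sum of eigenvalues of residues, hence zero. Its associated graded is an $f$-stable subsheaf of \eqref{gr}. Such a subsheaf has degree at most zero, with equality only if it comes from a submodule for the principal $\mathfrak{sl}_2$. Thus at every point of $X$ the associated graded of the fibre is such a submodule.

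A flat reduction to a proper parabolic would give a flat line of extremal vectors in some $V_\la$ with $\la\neq0$. The associated graded line would be extremal and $\mathfrak{sl}_2$-invariant. This is impossible, since the principal $\mathfrak{sl}_2$ lies in no proper parabolic. A flat automorphism extends over $S$ because the residues have imaginary eigenvalues. It preserves the Harder--Narasimhan filtration \eqref{gr}, so it is an automorphism of the oper, and is trivial. This proves a).

For c), apply the first paragraph to the Lie algebra of the monodromy group. At $z_1$ it contains the centraliser of the residue. The associated graded of this centraliser is $\ker\mathrm{ad}f$, which generates $\mathfrak g^\vee$ as an $\mathfrak{sl}_2$-module.

For b), it suffices to treat the direct summand $\mathrm{ad}\,P$ of $\End V_\chi$. Suppose $\sum c_ip_i=\nabla_\chi\xi$ with $\xi\neq0$. Again $\xi$ extends holomorphically over $S$. Its lowest nonzero component $\xi_k$ has $k\geq0$, by \eqref{gr}. Then $[f,\xi_k]$ is nonzero and lies in the Kostant slice, which is complementary to the image of $\mathrm{ad}f$. This is a contradiction.
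\end{proof}

\subsection{The theorem of Beilinson and Drinfeld}

We pass freely between left and right $D$-modules, so that sections of right modules behave as top forms. Direct images of $D$-modules are written $\pi_+$.

Let $\CI_V$ be the Satake $D$-module of $V$ on the Hecke stack. Let $\bH_V$ be the Hecke functor, taking $D_\nu$-modules on $\Bun$ to complexes on $\Bun\times\Xo$. We need the following form of the main result of \cite{BD}; see also \cite{R,EFK2,F1}. It is local at $x$, and so is unaffected by level structures at $S$.

\medskip\noindent
{\bf (BD)} \emph{Each local section $a$ of $\CV$ determines a section $\hat a$ of $\CI_V$, twisted in the same way as $\omega_\la$. The map $a\mapsto\hat a$ is $\CO_X$-linear, natural in $V$, takes tensor products to convolutions, and satisfies $\hat s_\la=\omega_\la$. Differentiation along $\Xo$ corresponds to the universal oper connection, whose coefficients act by convolution as the Hamiltonians:}
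\[
\nabla_{\SH}=\nabla_0+\sum_i p_i\,\SH_i .
\]
\emph{For a section $m$ of a $D_\nu$-module $M$, let $a\star m$ be the class of $\hat a\cdot m$. Then}
\begin{equation}\label{BDiso}
\CV\otimes R\Gamma(\Bun,M)\longrightarrow R\Gamma(\Bun,\bH_VM),\qquad a\otimes m\mapsto a\star m,
\end{equation}
\emph{is an isomorphism compatible with $\nabla_\SH$ and with the action of $R_\nu$.}
\medskip

The last assertion is the eigenproperty $\bH_VD_\nu\simeq D_\nu\boxtimes\CV$, read through the adjunction between $\bH_V$ and $\bH_{V^*}$.

\subsection{An algebra of Hecke operators}\label{algebra}

By Kashiwara's theorem \cite{K}, a regular holonomic module $M$ has a Hermitian dual $M^\dagger$. It carries a universal sesquilinear pairing with $M$, valued in distributions, and corresponds to the conjugate dual perverse sheaf. This construction commutes with smooth pull-back, external products and proper direct images. In a direct image, the pairing of the classes of two sections is the push-forward of their pairing.

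It follows that $\dagger$ is an antilinear tensor anti-equivalence $V\mapsto V^\dagger$ of the Satake category. It fixes the simple objects, and hence induces $\sigma\mapsto\sigma^\dagger$ on local systems. We identify $V_\la^\dagger$ with $V_\la$ so that $\omega_\la$ pairs with itself to give the measure $|\omega_\la|^2$.

Let $\CD'$ be the space of twisted distributional half-densities on the stack $\Bun$, meaning compatible families of distributions on all charts. For $a\in\CV_x$ and $b\in\CV^\dagger_x$ define an operator on $\CD'$ by
\[
H_x(a,b)\,\psi=q_*\big(\langle\hat a,\hat b\rangle\cdot q'^*\psi\big).
\]
The product makes sense because the Hecke stack is locally the product of $\Bun\times\Xo$ and the Grassmannian, and $\langle\hat a,\hat b\rangle$ is singular only along the second factor. The map $q$ is proper on the support. The result depends smoothly on $x$, and $H_x(s_\la,s_\la)=H_\la(x)$.

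By (BD) and the compatibilities above, $H_x(a,b)$ is sesquilinear and natural in $V$. It commutes with the Hamiltonians and their conjugates, and satisfies
\begin{equation}\label{relations}
\begin{gathered}
H_x(a,b)H_x(a',b')=H_x(a\otimes a',b\otimes b'),\\
\pa_xH_x(a,b)=H_x(\nabla_\SH a,b),\qquad \bar\pa_xH_x(a,b)=H_x(a,\nabla_{\SH'}b).
\end{gathered}
\end{equation}
Operators at different points commute.

Let $I_x$ be the $G^\vee$-torsor of isomorphisms $h:P_x\simeq P_x^\dagger$. Its coordinate ring is spanned by the matrix coefficients $h(a,b)$, with relations given by naturality and tensor products. Hence the commutative algebra
\[
\CA_x=R_\nu\otimes\overline{R_{-\nu}}\otimes\CO(I_x)
\]
acts on $\CD'$, with $h(a,b)$ acting as $H_x(a,b)$.

\subsection{Eigendistributions}

\begin{propn}\label{eigen}
Let $\psi\in\CD'$ be nonzero.
\begin{itemize}
\item[a)] If $\psi$ satisfies \eqref{system}, there is a unique isomorphism $h:\sigma_{\chi'}\simeq\sigma_\chi^\dagger$, and $H_\la(x)\psi=h(s_\la,s_\la)\psi$.
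\item[b)] If $H_\la(x)\psi=\beta_\la(x)\psi$ for all $\la$ and $x$, then $\psi$ satisfies \eqref{system} for a pair $(\chi,\chi')$ determined by the functions $\beta_\la$. If moreover $\bar\beta_\la=\beta_{\la^*}$, then $\chi'=\chi^*$.
\end{itemize}
\end{propn}

\begin{proof}
Let $\CA$ be the quotient of $\CA_x$ by the annihilator of $\psi$. It is a nonzero finitely generated algebra.

a) For flat sections $a$ and $b$, the vector $H_x(a,b)\psi$ does not depend on $x$, by \eqref{relations}. So $\operatorname{Spec}\CA$ lies in the fixed scheme of the monodromy on $I_x$. By Lemma \ref{opers} a), this scheme is a single reduced point if it is nonempty.

b) Consider the tautological point $(\chi,\chi',h)$ with values in $\CA$. Through $h$, the oper flag of $\chi'$ at $x$ defines a Borel reduction of $\sigma_\chi$ at $x$. Extend it horizontally to the formal disc, with coordinate $z$. Its extremal covectors $\xi_\la=h(\,\cdot\,,s_\la(x))$ are then flat. By \eqref{relations}, $\xi_\la(s_\la(z))$ is the holomorphic Taylor series of $\beta_\la$ at $x$.

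This series is nonzero. To see this, specialise to a complex point of $\CA$. At the generic point of the disc, the oper flag moves inside one orbit of the flat Borel subgroup. Its derivative has nonzero components along all negative simple roots, and this is possible only in the open orbit. Thus no $\beta_\la$ vanishes on an open set.

We may therefore choose $x$ so that $\beta_\la(x)\neq0$ for finitely many $\la$ spanning the coweights. The two Borel reductions are then opposite, and define a generic Miura oper over $\CA$. Its Cartan connection has components $\pa\log\beta_\la$, which have complex coefficients. The Miura transformation \cite{F2} recovers the oper from the Cartan connection, so $\chi$ is a complex point of $\Op_\nu$.

In the same way, $\chi'$ is the Miura transform of $\pa\log\bar\beta_\la$. This also gives the last assertion.
\end{proof}

\section{Outline of the proof of the analytic Langlands correspondence}

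Theorem \ref{main} rests on the following three results. In all of them $s\geq1$.

\begin{thm}\label{bounded}
The integral \eqref{hecke} converges absolutely and defines a bounded operator on $\CH_\nu$. The bound is locally uniform in $x\in\Xo$.
\end{thm}

This is proved in Section \ref{sec-bounded}. It allows us to regard square-integrable functions as distributions on the stack.

\begin{lem}\label{L1}
Elements of $\CH_\nu$ are locally integrable on every chart. The resulting inclusion $\CH_\nu\subset\CD'$ is continuous and commutes with the Hecke operators.
\end{lem}

\begin{proof}
By uniformisation, every parabolic bundle is a modification at $x$ of every other. So the charts $q':q^{-1}(U)\to\Bun$, with $q^{-1}(U)\subset\Hk_\la(x)$ and $\la$ varying, cover $\Bun$. Let $\psi_1\geq0$ be a test function on $U$. On such a chart, $|\psi|$ integrates against the smooth density $|\omega_\la|^2q^*\psi_1$ to
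\[
\langle H_\la(x)|\psi|,\psi_1\rangle\leq C\|\psi\|.
\]
The last assertion follows from Fubini's theorem.
\end{proof}

\begin{thm}\label{L2}
Every $\BF_\chi$ is semisimple and has regular singularities. Every single-valued solution of \eqref{system} on $U$ belongs to $\CH_\nu$, and satisfies \eqref{system} as an element of $\CD'$.
\end{thm}

\begin{thm}\label{existence}
If $\sigma_{\chi'}\simeq\sigma_\chi^\dagger$, then $\BF_{\chi'}\simeq\BF_\chi^\dagger$.
\end{thm}

These are proved in Sections \ref{sec-L2} and \ref{sec-existence}.

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
Part a) follows from Theorem \ref{bounded}, Lemma \ref{L1} and the symmetry of $|\omega_\la|$.

Let $\psi$ be a nonzero single-valued solution of \eqref{system} on $U$. By Theorem \ref{L2} and Proposition \ref{eigen} a), it is a Hecke eigenvector in $\CH_\nu$ with eigenvalues $\beta_\la=h(s_\la,s_\la)$. Part a) gives $\bar\beta_\la=\beta_{\la^*}$. Hence $\chi'=\chi^*$, and $\chi$ is real.

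Conversely, every joint eigenvector in $\CH_\nu$ is such a solution, by Proposition \ref{eigen} b). The joint eigenspaces are therefore the nonzero spaces $\CH_\chi$. By Theorem \ref{existence}, every real oper occurs.

It remains to exclude continuous spectrum. Let $\Pi$ be the spectral measure of the operators $H_\la(x)$, with $x$ in a countable dense set. For $\psi\in\CH_\nu$ put $\mu(\cdot)=\|\Pi(\cdot)\psi\|^2$. Since $\CD'$ is defined by countably many charts, the theorem on generalised eigenvectors \cite{GV} gives
\[
\Pi(\Omega)\psi=\int_\Omega\psi_\beta\,d\mu(\beta),\qquad\psi_\beta\in\CD'.
\]
The Hecke operators are continuous on $\CD'$ and smooth in $x$. So for almost all $\beta$, the distribution $\psi_\beta$ is a joint eigenvector with eigenvalue $\beta$. Also $\psi_\beta|_U\neq0$ for almost all $\beta$, since $\Pi(\Omega)\psi\neq0$ whenever $\mu(\Omega)>0$.

By Proposition \ref{eigen}, $\psi_\beta|_U$ is a solution of \eqref{system}. By the first step it is an eigenvector in $\CH_\nu$, with the same eigenvalue $\beta$. A separable Hilbert space has only countably many such eigenvalues, so $\mu$ is atomic. This proves b) and c).

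The real opers thus form a countable real analytic set, which must be discrete. Finally, if $\sigma_{\chi_1}\simeq\bar\sigma_\chi$, then Theorem \ref{existence} gives a solution of \eqref{system} with $\chi'=\chi_1^*$. We have seen that this forces $\chi_1=\chi$.
\end{proof}

\section{Boundedness of the Hecke operators}\label{sec-bounded}

We first treat compact surfaces, with a bound that is uniform in the surface. Until Section \ref{family} we assume $s=0$.

\subsection{Eigensheaves on compact surfaces}\label{unram}

Let $\Loc$ be the variety of irreducible $G^\vee$-local systems without automorphisms. We use three results.

\begin{itemize}
\item[(U1)] \cite{GR,FR} For $\sigma\in\Loc$ there is an irreducible perverse Hecke eigensheaf $F_\sigma$ with nilpotent singular support. Every eigenobject with eigenvalue $\sigma$ is a sum of shifts of $F_\sigma$. Under the Betti geometric Langlands equivalence, $F_\sigma$ corresponds, up to shift, to the skyscraper at $\sigma$.
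\item[(U2)] \cite{BD,AGKRRV,FR} The module $\Delta_\chi$ is regular holonomic, irreducible, and corresponds to $F_{\sigma_\chi}$. Its eigenisomorphisms are compatible with fusion and take $a\star u$ to $u\boxtimes a$.
\item[(U3)] \cite[Section 13]{AGKRRV} The forgetful functor from $\sigma$-eigenobjects has a left adjoint, Beilinson's projector. Its value on $M$ is a colimit of objects of the following form: apply $\bH_{V_1}\cdots\bH_{V_k}$ to $M$, tensor with $V'_{1,\sigma}\boxtimes\dots\boxtimes V'_{k,\sigma}$, and integrate over $X^k$. Here the $V_i$ and $V_i'$ are finite-dimensional representations.
\end{itemize}

Apply (U3) to the extension by zero of the skyscraper at a point $E'\in U$. The result is nonzero, because $F_\sigma$ has a nonzero stalk at $E'$. By (U1), $F_\sigma$ is therefore a constituent of one of the terms of the colimit. Over a dense open set, it is thus a subquotient of a local system
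\begin{equation}\label{GM}
E\longmapsto H^j_c\big(Z(E,E'),\ \mathrm{IC}\otimes(V'_{1,\sigma}\boxtimes\dots\boxtimes V'_{k,\sigma})\big).
\end{equation}
Here $Z(E,E')$ is the variety of chains of $k$ modifications from $E$ to $E'$ at variable points, and $\mathrm{IC}$ is the twisted product of the Satake sheaves. There are countably many possible \emph{types} $(j,k,V_i,V_i')$.

\subsection{The lowest Hodge piece}

Let $\chi_0$ be the uniformising oper, and put $F=\Delta_{\chi_0}$. For $\sigma=\sigma_{\chi_0}$ the coefficients in \eqref{GM} are real variations of Hodge structure. By Saito's theory \cite{Sa}, $F$ is therefore generically a polarised complex variation of Hodge structure. It is a polarised Hodge module on each chart.

Normalise the Hodge types to be $(p,w-p)$ with $0\leq p\leq w$, both extremes occurring. Let $\CL\subset F$ be the lowest piece of the Hodge filtration. Generically $\CL$ is $K^{1/2}$ tensored with the bundle of type $(w,0)$. So the Hodge norm $|v|^2$ of $v\in\CL$ is a half-density.

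Recall that the lowest piece of a projective direct image is the direct image of the lowest piece. On it, the polarisation is the $L^2$ pairing along the fibres \cite{Sa,SY}.

\begin{lem}\label{transport}
There are maps $A_\la:q^*\CL\to q'^*\CL$ on $\Hk_\la$ with the following properties.
\begin{itemize}
\item[a)] For general $E$ and $x$, and all $v\in\CL_E$,
\[
\int_{q^{-1}(E)}|\omega_\la|^2\,|A_\la v|^2=C_\la\,\varrho(x)^{-n}\,|v|^2 .
\]
Here $\varrho|dx|$ is the hyperbolic metric, and $C_\la$ does not depend on $X$.
\item[b)] $A_{\la^*}(E',E)\,A_\la(E,E')=1$ for general $(E,E')\in\Hk_\la$.
\end{itemize}
\end{lem}

\begin{proof}
Let $V=V_\la$. The local system $V_{\chi_0}$ is a sum of symmetric powers of the uniformising local system. The highest one, $\mathrm{Sym}^n$, occurs once, and $s_\la$ spans its part of type $(n,0)$.

The general fibre of the Hodge module $\bH_VF\simeq F\boxtimes V_{\chi_0}$ is the middle intersection cohomology of an $n$-dimensional Schubert variety with coefficients in $F$. Its types $(p,p')$ therefore satisfy $p,p'\geq0$ and $p+p'=w+n$. The isotypic summand $F\boxtimes\mathrm{Sym}^n$ carries the product Hodge structure up to a shift of types. The product structure already reaches both ends of the allowed range, so there is no shift.

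Hence $v\boxtimes s_\la$ lies in the lowest piece of $\bH_VF$ for every $v\in\CL$. Schubert varieties have rational singularities, so the lowest piece of $\CI_V$ is generated by $\omega_\la$. Thus $v\boxtimes s_\la$ is the class of $\omega_\la A_\la v$, for a unique $\CO$-linear map $A_\la$ on the closure of $\Hk_\la$.

a) The polarisation of the summand is a constant multiple of the product polarisation. This gives the formula with some factor $\beta(x)$. To find it, let $\psi_0\in\CD'$ be the polarisation pairing of $u$ with itself. Since $u\boxtimes s_\la$ is the class of $\omega_\la u$, we have $H_\la(x)\psi_0=\pm\beta(x)\psi_0$. By Proposition \ref{eigen} a), $\beta=|h(s_\la,s_\la)|$.

On the disc, the uniformising oper has a $\mathrm{PSL}_2(\mathbb R)$-equivariant isomorphism with its $\dagger$. By uniqueness, $h$ descends from it. Hence $\beta=C_\la\varrho^{-n}$.

b) Consider chains $E\dashrightarrow E'\dashrightarrow E''$ of types $\la$ at $x$ and $\la^*$ at $y$. The section $b=A_{\la^*}A_\la v$ represents the class $v\boxtimes s_\la(x)\boxtimes s_{\la^*}(y)$.

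Forgetting $E'$ maps the variety of chains birationally onto a Beilinson--Drinfeld Schubert variety, which is normal \cite{Z}. So $b$ descends to it near the locus $e=\{x=y,\ E''=E\}$. The form $\omega_\la\omega_{\la^*}$ becomes a section $\Omega$ of the lowest Hodge piece of its intersection module. Locally on the base, embed this variety in a trivial projective bundle, so that $\pa_x$ acts on the module.

On $x=y$ the module becomes $\CI_{V\otimes V^*}$, which has the delta module of $e$ as a summand. Let $\mathrm{pr}$ denote restriction to $x=y$ followed by projection to this summand. The summand has type $(n,n)$, while top forms have type $(2n,0)$. Therefore $\mathrm{pr}(\Omega\pa_x^j)=0$ for $j<n$, and $\mathrm{pr}(\Omega\pa_x^n)$ is killed by the ideal of $e$. In a flat frame of $F$, the Leibniz rule gives
\[
\mathrm{pr}\big((\Omega b)\pa_x^n\big)=c\cdot b(e),
\]
with $c$ independent of $b$.

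By compatibility with fusion, the same operation takes the class $v\boxtimes s_\la\boxtimes s_{\la^*}$ to $\pm\langle\nabla^ns_\la,s_{\la^*}\rangle\,v$. The factor is nonzero, since $f^n$ maps the highest weight line onto the lowest. The same computation applies with $v=b=u$, and shows that $c$ equals this factor. Hence $b(e)=v$.
\end{proof}

\subsection{The Schur test}

Let $r$ be the rank of $\CL$. It is at most the rank of $\BF_\chi$, which depends only on $G$ and the genus. Sum Lemma \ref{transport} a) over an orthonormal basis. This bounds the integrals of $|\omega_\la|^2\|A_\la\|^2$ along the fibres of $q$ by $rC_\la\varrho^{-n}$. Likewise, the integrals of $|\omega_\la|^2\|A_{\la^*}\|^2$ along the fibres of $q'$ are at most $rC_{\la^*}\varrho^{-n}$.

By Lemma \ref{transport} b), $\|A_\la\|\,\|A_{\la^*}\|\geq1$. Inserting this in \eqref{hecke} and applying the Cauchy--Schwarz inequality, we find
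\begin{equation}\label{schur}
\|H_\la(x)\|\leq r\,(C_\la C_{\la^*})^{1/2}\,\varrho(x)^{-n}
\end{equation}
for general $x$. Fatou's lemma, applied to nonnegative test functions, extends this to all $x$.

\subsection{Degeneration to the double}\label{family}

Now let $s\geq1$. Glue $X$ to a second copy $X'$ along $S$. This gives a stable curve $C_0$ of genus $2g+s-1\geq2$. Choose a cocharacter $\theta$ and an integer $m$ such that $\theta/m$ lies inside the fundamental alcove. Choose an algebraic smoothing $C_\tau$ of $C_0$, with local equations $\zeta\zeta'=t_j(\tau)$ at the nodes, where $t_j$ vanishes to order $m$ at $\tau=0$.

Give the nodes a $\mu_m$-orbifold structure \cite{AV}. Let $\fB$ be the stack of $G$-bundles on the fibres, with local type $\theta$ at the nodes. It is smooth over the base, as there are no obstructions on curves. For $\tau\neq0$ its fibre $\fB_\tau$ is the stack of $G$-bundles on $C_\tau$. Orbifold bundles of type $\theta$ are parabolic bundles \cite{BS}, and the centraliser of the local type is $T$. Hence
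\[
\fB_0=\big(\widetilde\Bun(X)\times\widetilde\Bun(X')\big)/T^S .
\]

\begin{proof}[Proof of Theorem \ref{bounded}]
The Hecke correspondences at points of $\Xo$, together with the sections $\omega_\la$, extend to the family $\fB$. The hyperbolic metrics of $C_\tau$ converge on compact subsets of $\Xo$ to that of $\Xo$. By \eqref{schur} and Fatou's lemma, $H_\la(x)$ is bounded on $L^2(\fB_0)$, locally uniformly in $x$. It does not act on the variables of $X'$. So the same bound holds on $L^2(\widetilde\Bun)$.

Apply this bound to $\psi\,\phi_k$ and $\psi_1\phi_k$. Here $\psi,\psi_1\geq0$ are test functions on $U$, and $\phi_k\geq0$ are unit vectors in $L^2(T^S)$ that become invariant under translations as $k\to\infty$. Fatou's lemma gives the bound on $\CH_0$. The kernel on $\CH_\nu$ has the same absolute value as the kernel on $\CH_0$, which completes the proof.
\end{proof}

\section{Square-integrability of the solutions}\label{sec-L2}

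We now prove Theorem \ref{L2}.

\subsection{Preliminaries on direct images}

For semisimple regular holonomic modules, the decomposition and hard Lefschetz theorems hold for projective maps \cite{M}. We need the following consequence. Twists pulled back from the base are allowed.

\begin{lem}\label{lefschetz}
Let $\CN$ be a semisimple regular holonomic right module, and let $\pi$ be a map to a stack $\mathcal Y$ that is projective on its support. Suppose that a global section of $\CN$ has nonzero class in $H^0(\mathcal Y,\pi_+\CN)$. Then its image in $\Gamma(\mathcal Y,\CH^0\pi_+\CN)$ is nonzero.
\end{lem}

\begin{proof}
Let $\ell:\CN\to\CN[2]$ be the Chern class of a relatively ample bundle. On underlying $\CO$-modules it acts through its image in $H^2(\CO)$, which is zero. So $\ell$ kills the class of the section.

The spectral sequence $H^p(\mathcal Y,\CH^{p'}\pi_+\CN)$ degenerates, and $\ell^p:\CH^{-p}\to\CH^p$ is an isomorphism. A class with leading term in $H^p(\mathcal Y,\CH^{-p})$, $p>0$, is therefore not killed by $\ell^p$.
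\end{proof}

We measure growth along a function $t$ by the Kashiwara--Malgrange filtration, indexed by real parts of exponents. The \emph{order} of a section is its level in this filtration, normalised so that $t^\alpha dt$ has order $\operatorname{Re}\alpha$. We use the following standard properties \cite{MM}.

\begin{itemize}
\item[(V1)] Morphisms do not decrease the order, and injective morphisms preserve it. Functions, and differential operators in variables on which $t$ does not depend, do not decrease it.
\item[(V2)] Let $t$ be pulled back from the base of a proper map. The class of a section in the direct image has at least the order of the section. If all orders upstairs are rational, so are those downstairs.
\item[(V3)] Let $t=\prod z_i^{m_i}$, and let $e$ be a section of a logarithmic connection whose residues have imaginary eigenvalues. Then $e\prod z_i^{l_i}dz$ has rational order, at least $\min_{m_i>0}(l_i+1)/m_i-1$.
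\end{itemize}

For a regular connection on the complement of a smooth divisor $t=0$, the order is the exponent of growth on sectors, up to logarithms.

\subsection{Solutions as periods of Hecke kernels}

Let $\CM_*$ be the direct image of $\CO_U$ under the graph map $U\to\Bun\times U$, twisted by $\nu$ and $-\nu$ on the two factors. Then
\[
R\Gamma(\CM_*)=D(U):=\Gamma(U,D_\nu).
\]
Hamiltonians on the first factor act by left multiplication, and operators on the second factor act by right multiplication. Let $\delta$ be the section corresponding to $1$, and let $\CM\subset\CM_*$ be the minimal extension.

We claim that $\delta\in\Gamma(\CM)$. On a chart, $\delta$ is a top form on the graph, with coefficients in a rank one connection having imaginary exponents. Lemma \ref{L1} says that it is locally square-integrable on the closure of the graph. On a resolution it therefore has no poles, and lies in the minimal extension there. The decomposition theorem projects it to a section of $\CM$, which equals $\delta$ on the graph and hence everywhere.

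Fix $V=V_\la$ with $\la\neq0$, and consider the module
\[
\CP=\CH^0(\bH_V^N\CM)\qquad\text{on}\quad\Bun\times U\times(\Xo)^N.
\]
By \eqref{BDiso}, the degree zero hypercohomology of $\bH_V^N\CM$ is $\CV^{\boxtimes N}\otimes\Gamma(\CM)$, and it consists of classes of sections. By Lemma \ref{lefschetz} and the decomposition theorem, it equals $\Gamma(\CP)$. Compose a splitting $\CP\to\bH_V^N\CM$ with $\CM\subset\CM_*$. This gives a morphism of complexes of $D$-modules on $(\Xo)^N$,
\begin{equation}\label{detect}
R\Gamma(\Bun\times U,\CP)\longrightarrow\CV^{\boxtimes N}\otimes D(U),
\end{equation}
which is the obvious inclusion on $H^0$.

Fix $\chi\in\Op_\nu$. Let $\CQ$ be the minimal extension of $\CP\otimes(V_\chi^\vee)^{\boxtimes N}$ to $\Bun\times U\times X^N$. It is semisimple. On $X^N$ consider the lattice
\[
\Lambda=(\CV\otimes\CV^\vee)^{\boxtimes N}\otimes R_\nu,
\]
with the logarithmic connection given by $\nabla_\SH$ on $\CV$ and by $\nabla_\chi$ on $\CV^\vee$. Its residues do not involve the $\SH_i$ and have imaginary eigenvalues. If $x$ is a coordinate at a puncture, $\pa_x$ therefore maps $x^{k+1}\Lambda$ onto $x^k\Lambda/x^{k+1}\Lambda$ for all $k\geq0$. For a local equation $y$ of the boundary of $X^N$, it follows that
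\begin{equation}\label{lattice}
\Lambda\subset D_{X^N}\cdot y^k\Lambda\qquad\text{for all }k.
\end{equation}
So the map $a\otimes r\mapsto a\star r\delta$ takes $\Lambda$ to sections of $\CQ$ over all of $X^N$.

Regard the $p_i$ as one-forms with values in $\CV\otimes\CV^\vee$, and define
\begin{equation}\label{det}
c=\sum_{w\in\mathfrak S_N}\mathrm{sgn}(w)\;p_{w(1)}(x_1)\boxtimes\dots\boxtimes p_{w(N)}(x_N)\in\Gamma(K_{X^N}\otimes\Lambda).
\end{equation}
Let $\pi$ be the projection along $X^N$, and let $[c]\in\Gamma(\Bun\times U,\CH^0\pi_+\CQ)$ be the class of $c$.

\begin{propn}\label{period}
We have $(\SH_j-\chi_j)[c]=0$ for all $j$. The annihilator of $[c]$ for the right action of $D(U)$ is exactly $\fm_\chi D(U)$.
\end{propn}

\begin{proof}
The identity section of $\CV\otimes\CV^\vee$ satisfies
\[
\nabla(\mathrm{id})=\sum_i(\SH_i-\chi_i)\,p_i .
\]
In each term of \eqref{det}, replace $p_j$ by $\mathrm{id}$ and differentiate in the corresponding variable. The terms with $i\neq j$ cancel by antisymmetry. So $(\SH_j-\chi_j)c$ is exact. Since $\SH_j\delta=\delta\SH_j$, the ideal $\fm_\chi D(U)$ also kills $[c]$ from the right.

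Let $Q\in D(U)$ lie outside this ideal. Choose a linear functional on $D(U)/\fm_\chi D(U)$ with value $1$ on $Q$. Combined with restriction to $(\Xo)^N$ and with \eqref{detect}, it gives a map
\[
H^0(\Bun\times U,\pi_+\CQ)\longrightarrow H^N\big((\Xo)^N,(\End V_\chi)^{\boxtimes N}\big).
\]
This map takes the class of $cQ$ to the antisymmetrised product of the classes of $p_1,\dots,p_N$. That product is nonzero by Lemma \ref{opers} b). Lemma \ref{lefschetz} now gives $[c]Q\neq0$.
\end{proof}

By transposition, $D(U)/\fm_\chi D(U)$ is the Hitchin system of an oper in $\Op_{-\nu}$, and every such oper arises in this way. Call this flat bundle $\BF$, with generator $u$. It suffices to study $\BF$.

Since $\BF$ has finite length, there is an affine chart $W$ such that the annihilator of $[c]$ is unchanged by restriction to $W\times U$. The module $\CK$ generated there by $[c]$ is semisimple and regular, and is a quotient of $\Delta_\chi|_W\boxtimes\BF$. Hence
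\[
\CK=\bigoplus_i M_i\boxtimes\BF_i,
\]
where the $\BF_i$ are simple regular connections on $U$. The map $u\mapsto[c]$ embeds $\BF$ in $\bigoplus_i\Gamma(W,M_i)\otimes\BF_i$. This proves that $\BF$ is semisimple and regular. It also shows that $u$ and $[c]$ have the same order along any boundary divisor of $U$.

\subsection{Growth at the boundary}

Let $\overline U$ be a smooth projective compactification of $U$ with normal crossings boundary. Let $\varpi^{1/2}$ be our trivialisation of $K^{1/2}$, and write local holomorphic solutions as $\varphi\,\varpi^{1/2}$. Let $Z$ be a boundary component, with local equation $t$ at a general point, and let $k$ be the order of $\varpi$ along $Z$.

\begin{propn}\label{growth}
For every imaginary $\nu$ and every oper, there is $a>-(k+1)/2$ such that all local solutions satisfy $\varphi=O(|t|^a)$ on sectors near a general point of $Z$.
\end{propn}

\begin{proof}
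\emph{Generic $\nu$.} The top form $\varphi\varpi$ has order $k$ more than the exponent of $\varphi$. So we must show that $[c]$ has order greater than $(k-1)/2$.

Let $Y$ be the variety of points $w\in W$, points of $(\Xo)^N$, and chains of $N$ modifications of type $\la$ from $E_w$ to a bundle in $U$. It is dense in the support of the module whose direct image is $\bH_V^N\CM$. The section $s_\la^{\boxtimes N}\star\delta$ is the class of a top form $\Omega$ on $Y$, with coefficients in a rank one connection having imaginary exponents. The measure $|\Omega|^2$ is the kernel of $H_\la(x_1)\cdots H_\la(x_N)$.

The half-density $|t|^{-k-1}\,\big|\log|t|\big|^{-1}\,|\varpi|$ is square-integrable near a general point of $Z$. By Theorem \ref{bounded} and Lemma \ref{L1},
\begin{equation}\label{finite}
\int\frac{|\Omega|^2}{|t|^{k+1}\,\big|\log|t|\big|}<\infty .
\end{equation}
The integral is over the part of $Y$ above a small neighbourhood of that point and above any compact subset of $W\times(\Xo)^N$.

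Choose a smooth model $\widetilde Y$ of $Y$ that is projective over $W\times\overline U\times X^N$, dominates the above support, and has normal crossings. Consider a prime divisor along which $\Omega$ has order $l$ and $t$ has order $m$. If it does not map into the boundary of $X^N$, then \eqref{finite} gives
\[
l+1>m(k+1)/2 .
\]
Equality is excluded because $\int d^2z/(|z|^2\,|\log|z||)$ diverges. For the remaining divisors the same inequality holds after multiplying $\Omega$ by a high power $y^L$.

Let $e$ be a local section of $(\CV^\vee)^{\boxtimes N}$. Away from $t=0$, the form $y^L\Omega\,e$ has no poles, so it is a section of the minimal extension on $\widetilde Y$. By (V3), its order is greater than $(k-1)/2$.

The decomposition theorem gives a morphism from $\CH^0$ of the direct image of this minimal extension to $\CQ$, over $W\times U\times X^N$. It takes the class of our form to $y^L(s_\la^{\boxtimes N}\star\delta)\otimes e$. This can be checked on $(\Xo)^N$, because $\CQ$ has no sections supported on the boundary. By (V1) and (V2), these sections of $\CQ$ have order greater than $(k-1)/2$.

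By Lemma \ref{opers} c), $V_{\chi_1}$ is irreducible for every $\chi_1\in\Op_\nu$. So $s_\la$ generates $\CV\otimes R_\nu$ under $\nabla_\SH$ on $\Xo$, the quotient being a coherent sheaf with zero fibres. Together with \eqref{lattice}, this shows that the sections $y^Ls_\la^{\boxtimes N}\otimes e$ generate a $D_{X^N}\otimes R_\nu$-module containing $\Lambda$. The algebra $R_\nu$ acts by differential operators on $W$, so neither it nor $D_{X^N}$ decreases the order. Thus $c$ has order greater than $(k-1)/2$. By (V2) the same holds for $[c]$. All exponents have rational real parts.

\emph{Arbitrary $\nu$.} Let $\mathbf m$ range over the affine space of pairs consisting of a complex $\nu$ and an oper. Fix $\mathbf m_0$ with imaginary $\nu$, and restrict the systems to a general algebraic curve transversal to $Z$. The solutions satisfy a minimal monic equation in $t\pa_t$, with coefficients rational in $\mathbf m$. It is Fuchsian for a Zariski dense set of $\mathbf m$. So its coefficients are regular at $t=0$ for $\mathbf m$ outside a hypersurface.

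The indicial roots $r_j(\mathbf m)$ are algebraic functions. The numbers $e^{2\pi\mathrm i r_j}$ are eigenvalues of a monodromy matrix that is holomorphic and invertible for all $\mathbf m$. Hence $\operatorname{Im}r_j$ is locally bounded. This rules out poles of the $r_j$, so they extend continuously.

The function $\min_j\operatorname{Re}r_j$ is thus continuous and semialgebraic on the real affine space where $\nu$ is imaginary. Almost everywhere there it is rational and greater than $-(k+1)/2$. It is therefore a constant $a_0>-(k+1)/2$.

Take a small complex disc centred at $\mathbf m_0$ whose boundary avoids the hypersurface. On its boundary, the solutions with fixed initial data are $O(|t|^{a_0-\epsilon})$, uniformly. They depend holomorphically on $\mathbf m$, so the maximum principle gives the same bound at $\mathbf m_0$.
\end{proof}

\subsection{Single-valued solutions}

\begin{proof}[Proof of Theorem \ref{L2}]
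Near any point of $\overline U$, with boundary $\prod t_i=0$, consider Deligne's extension with exponents prescribed by Proposition \ref{growth}. The generator $u$ is a holomorphic section of it in codimension one, and hence everywhere. So $\varphi=O(\prod|t_i|^{a_i})$ on sectors, with $a_i>-(k_i+1)/2$.

A single-valued solution $\psi$ is locally a finite sum of products $\varphi\bar\varphi'|\varpi|$. It is thus dominated by the half-density $\prod|t_i|^{2a_i}|\varpi|$, which is square-integrable. This proves $\psi\in\CH_\nu$.

Now take a chart $W$, and a function $g$ on it whose nonvanishing locus maps to $U$. Resolve $g=0$ so that the map to $\overline U$ becomes regular. By Lemma \ref{L1} the dominating half-density is locally integrable. On the resolution, the density $\psi$ is therefore a sum of terms $z^\alpha\bar z^{\alpha'}$, times powers of logarithms and real analytic functions, with $\operatorname{Re}\alpha_i>-1$ and $\operatorname{Re}\alpha_i'>-1$.

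Let $Q$ be a holomorphic differential operator on $W$ that kills $\psi$ where $g\neq0$. For $\operatorname{Re}\epsilon$ large,
\[
Q\big(|g|^{2\epsilon}\psi\big)=\epsilon\,|g|^{2\epsilon}\psi_\epsilon .
\]
Here $\psi_\epsilon$ is polynomial in $\epsilon$ and has an expansion of the same form, with the $\alpha_i$ lowered by integers and the $\alpha_i'$ unchanged. When $\operatorname{Re}\alpha'>-1$, the distribution $z^{\alpha+m\epsilon}\bar z^{\alpha'+m\epsilon}$ is holomorphic for $\operatorname{Re}\epsilon\geq0$, as one sees by integrating by parts in $\bar z$. Letting $\epsilon\to0$ gives $Q\psi=0$. The antiholomorphic equations are treated in the same way.
\end{proof}

\section{Existence of single-valued solutions}\label{sec-existence}

We prove Theorem \ref{existence} using the family $C_\tau$ of Section \ref{family}.

\subsection{The Hitchin system in the family}

Opers on $C_\tau$ extend to an affine bundle over the base, defined using the relative dualising sheaf. Its fibre at $\tau=0$ consists of pairs $(\chi,\eta)\in\Op_\mu(X)\times\Op_{-\mu}(X')$, with $\mu$ taken modulo the Weyl group.

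The Hamiltonians come from the centre of the affine algebra, at one point of $\Xo$ and one point of its copy in $X'$. This construction is local on the curve, so it gives relative differential operators on $\fB$. The relations among them hold for $\tau\neq0$, and hence for $\tau=0$. On $\fB_0$ they are the Hamiltonians of $X$ and of $X'$.

Let $\widetilde U\subset\widetilde\Bun$ be the preimage of $U$, and put $\fU_0=(\widetilde U\times\widetilde U)/T^S$. Over $\fU_0$ the symbols have no common zero outside the zero section, and their number equals the dimension. The same then holds on an open set $\fU\subset\fB$ containing $\fU_0$. So the Hitchin systems form a holomorphic family of flat vector bundles on the fibres $\fU_\tau$.

Write $\BF_{\chi,\eta}$ for the member of this family at $\tau=0$. The generators of $T^S$ act on it. If $\chi\in\Op_\nu$, its successive quotients under this action are the flat bundles
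\begin{equation}\label{pieces}
\BF_\chi^{\,\mu}\boxtimes\BF_\eta^{\,-\mu},
\end{equation}
with $\mu$ in the Weyl orbit of $\nu$, all occurring with the same multiplicity. Here $\BF_\chi^{\,\mu}$ is the Hitchin system with twist $\mu$, regarded on $\widetilde U$. The monodromy of \eqref{pieces} along $T^S$ is $e^{2\pi\mathrm i\mu}$. It distinguishes the different imaginary $\mu$.

\subsection{Traces of monodromy}

Let $\gamma$ be a loop in $\fU_0$, and let $\tau\to0$ along a ray. Then $\gamma$ deforms to a loop in $\fU_\tau$. The varieties $\Loc$ of the surfaces $C_\tau$ are identified with one another. Define
\[
\Theta^\tau_\gamma(\sigma)=\tr\big(\gamma\ \big|\ F_\sigma|_{\fU_\tau}\big),\qquad\sigma\in\Loc.
\]

\begin{lem}\label{traces}
The function $\Theta_\gamma^\tau$ is regular on $\Loc$ and satisfies
\begin{equation}\label{reality}
\Theta^\tau_\gamma(\sigma^\dagger)=\overline{\Theta^\tau_{\gamma^{-1}}(\sigma)} .
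\end{equation}
For small $\tau$ outside a countable set, it belongs to a finite list of functions that does not depend on $\tau$.
\end{lem}

The last assertion is a weak form of the local constancy studied in \cite{FK}. We give a direct proof.

\begin{proof}
On sheaves with nilpotent singular support, the stalk at a very stable point is corepresented by a compact object, on which $\gamma$ acts. By (U1) this object gives a perfect complex on $\Loc$, whose fibre at $\sigma$ is dual to the stalk of $F_\sigma$. The fibres are concentrated in one degree. So the complex is a shifted vector bundle, and the trace is regular.

The sheaf $F_\sigma^\dagger$ is an irreducible eigensheaf with eigenvalue $\sigma^\dagger$. By uniqueness it is $F_{\sigma^\dagger}$, which gives \eqref{reality}.

For the last assertion, work on one component of $\Loc$. Choose a local algebraic section $E'(\tau)$ of $\fU$, and a countable algebraically closed field $k_0$ over which everything is defined. The property that $F_\sigma$ is a subquotient of \eqref{GM} of a given type is an algebraic statement about $D$-modules. The generic pairs $(\tau,\sigma)$ in the relative de Rham moduli space are conjugate under $\mathrm{Aut}(\BC/k_0)$. So one type works for all of them. For each $\tau$ transcendental over $k_0$, it thus works for a set of $\sigma$ that is dense in the classical topology.

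For this type, the stratified varieties $Z(E,E'(\tau))$ form a topological fibration over the complement of a hypersurface in $\fU$. We may move $\gamma$ so that its deformations avoid the hypersurface for all small $\tau\neq0$. Take coefficients in the universal local system. Then \eqref{GM} is computed by a perfect complex over the ring of functions on the representation variety, and $\gamma$ acts by an endomorphism that does not depend on $\tau$.

Hence the eigenvalues of $\gamma$ on $F_\sigma$ are roots of a fixed monic polynomial with regular coefficients. Their number is the rank of the Hitchin system on a component containing opers. On any component it is bounded by the rank of \eqref{GM}. So $\Theta^\tau_\gamma$ also satisfies a fixed monic polynomial equation, which has only finitely many regular solutions.
\end{proof}

\subsection{Passage to the limit}

Let $\mu$ be imaginary, and let $(\chi_1,\eta_1)\in\Op_\mu\times\Op_{-\mu}$. A \emph{gluing} $\mathbf g$ is a collection of isomorphisms between the fibres at the $z_j$, taking the residues of $\chi_1$ to the negatives of those of $\eta_1$.

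The residues are regular with imaginary eigenvalues. So gluings are the same as identifications of the two local systems along the boundary circles. They form a torsor under the product of the centralisers of the residues, and these torsors vary in a smooth family. By Lemma \ref{opers} a), each gluing defines a point $\sigma(\chi_1,\eta_1,\mathbf g)\in\Loc$.

\begin{propn}\label{limit}
For every imaginary $\mu$ there is a pair $(\Theta_\gamma,\Theta_{\gamma^{-1}})$ of functions on $\Loc$ satisfying \eqref{reality} such that
\begin{equation}\label{traceformula}
\tr\big(\gamma^{\pm1}\ \big|\ \BF_{\chi_1,\eta_1}\big)=\Theta_{\gamma^{\pm1}}\big(\sigma(\chi_1,\eta_1,\mathbf g)\big)
\end{equation}
for all $(\chi_1,\eta_1)$ in $\Op_\mu\times\Op_{-\mu}$ or in $\Op_{-\mu}\times\Op_\mu$, and all gluings $\mathbf g$.
\end{propn}

\begin{proof}
First let $\mu$ be generic. By Kronecker's theorem, the limit points of $(t_j(\tau)^{\mu_j})_j$ along our ray fill a translate of the maximal compact subgroup of $(T^\vee)^S$. By Lemma \ref{traces}, only finitely many pairs $(\Theta^\tau_\gamma,\Theta^\tau_{\gamma^{-1}})$ occur outside a countable set of $\tau$. One of them therefore occurs for a set of $\tau$ whose limit points contain an open subset of that translate. Such a subset is Zariski dense in $(T^\vee)^S$. Fix this pair.

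Extend $(\chi_1,\eta_1)$ to a holomorphic family of opers on $C_\tau$. In the $j$-th neck the connection form is
\[
\big(A_j+O(|\zeta|+|\zeta'|+|\tau|)\big)\,\frac{d\zeta}{\zeta},
\]
where the residue $A_j$ is diagonalisable with imaginary eigenvalues. Radial transport for the leading term is bounded, and the error terms are integrable along the neck. The monodromy on $C_\tau$ is therefore
\[
\sigma\big(\chi_1,\eta_1,\mathbf g^0\cdot(t_j^{A_j})_j\big)+o(1),
\]
for a gluing $\mathbf g^0$ that does not depend on $\tau$.

By (U2), the value of $\Theta^\tau_{\gamma^{\pm1}}$ at this monodromy is the trace of $\gamma^{\pm1}$ in the Hitchin system on $\fU_\tau$. As $\tau\to0$ this trace tends to the left side of \eqref{traceformula}. So \eqref{traceformula} holds for a Zariski dense set of gluings, and hence for all. The same set of $\tau$ serves for $-\mu$.

For arbitrary imaginary $\mu$, choose generic parameters converging to it for which the chosen pair is the same. Opers and gluings deform along with the parameter, so \eqref{traceformula} follows by continuity.
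\end{proof}

\begin{proof}[Proof of Theorem \ref{existence}]
On $X'$ take $\eta=\chi^*$ and $\eta'=\chi'^*$, so that $\sigma_{\eta'}\simeq\sigma_\eta^\dagger$. For any gluing $\mathbf g$ of $(\chi,\eta)$, there is then a gluing $\mathbf g'$ of $(\chi',\eta')$ with
\[
\sigma(\chi',\eta',\mathbf g')=\sigma(\chi,\eta,\mathbf g)^\dagger .
\]
Proposition \ref{limit} and \eqref{reality} give
\[
\tr\big(\gamma\ \big|\ \BF_{\chi',\eta'}\big)=\overline{\tr\big(\gamma^{-1}\ \big|\ \BF_{\chi,\eta}\big)}
\]
for every loop $\gamma$. So $\BF_{\chi',\eta'}$ and $\BF_{\chi,\eta}^\dagger$ have the same composition factors.

Keep the factors with monodromy $e^{-2\pi\mathrm i\nu}$ along $T^S$, and restrict them to $\widetilde U\times\{\mathrm{pt}\}$. By \eqref{pieces}, $\BF_{\chi'}$ and $\BF_\chi^\dagger$ have the same composition factors. Both are semisimple and regular by Theorem \ref{L2}, so they are isomorphic.
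\end{proof}

This completes the proof of Theorem \ref{main}.

\end{document}
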